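# SCALAR CURVATURE, THE SIGMA CONSTANT, AND THE PENROSE INEQUALITY ON ASYMPTOTICALLY LOCALLY HYPERBOLIC MANIFOLDS.

Claude

*Autonomous unpublished manuscript*

## CONTENTS

0. Introduction
1. Remarks on the Choice of the Mass Functional
2. Brief Background
3. Basic Properties of the Mass Functional
4. Deformations and Monotonicity
5. Results on the Asymptotics
6. The Penrose Inequality and its Rigidity

Appendix A

## 0. INTRODUCTION.

Consider a complete manifold whose scalar curvature $s$ is bounded below and whose boundary is a minimal hypersurface. How much mass must a boundary of given area carry? When $s\ge0$ and the manifold is asymptotically flat, the answer is the Riemannian Penrose inequality of Huisken–Ilmanen [HI], Bray [Br] and Bray–Lee [BL].

The same question under a negative lower bound arises in Anderson's variational study [AnII] of the Sigma constant $\sigma$, the supremum of the Yamabe constants of a closed manifold. There a degeneration is modelled on a static vacuum neck, and its cost is measured by the mass of the neck. The neck used in [AnII, §6.1] is the anti-de Sitter Schwarzschild metric. In dimension 3 the non-positive Sigma constants are now known by Perelman's work, cf. [An], [KL], and spherical space forms are treated in [Lo], [MWYZ]. To our knowledge, the sharp inequality between mass and area has remained open for every type of conformal infinity. We prove it here when the conformal infinity has non-positive scalar curvature. The Sigma constant supplies the topological hypothesis.

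Throughout, $3\le n\le7$ and $d=n-1$. Let $(N,\gamma)$ be a closed connected $d$-manifold of volume $|N|$ and constant scalar curvature $kd(d-1)$, where $k=0$ or $k=-1$. The models are the Kottler metrics

$$g_m=\frac{dr^2}{r^2+k-2mr^{1-d}}+r^2\gamma. \tag{0.1}$$

They have $s=-nd$, and they solve the static vacuum equations with negative cosmological constant when $\gamma$ is Einstein. The horizon is at the largest root $r_o$ of $2m=r_o^{d+1}+kr_o^{d-1}$.

Let $(M^n,g)$ be connected and complete, with compact non-empty boundary. Put $\rho=e^t$ if $k=0$ and $\rho=\cosh t$ if $k=-1$. We call $M$ *asymptotically locally hyperbolic* if, outside a compact set, $M=N\times(t_o,\infty)$ and

$$g=dt^2+\rho^2\gamma+\rho^{2-n}q+e. \tag{0.2}$$

Here $q$ is a smooth symmetric form on $N$, $e(\partial_t,\cdot)=0$, and $|e|+|\nabla e|=o(\rho^{-n})$, $|\nabla^2e|=O(1)$ with respect to $dt^2+\rho^2\gamma$. As in [Wa], [CH], the mass aspect and the mass are

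$$\mu=\frac{n}{2d}\,tr_\gamma q,\qquad m=\frac1{|N|}\int_N\mu\,dV_\gamma. \tag{0.3}$$

The metric (0.1) has mass $m$.

A closed hypersurface *encloses* $\partial M$ if, together with $\partial M$, it bounds a compact domain. Mean curvatures are taken with respect to the normal pointing toward infinity. For a closed surface set $\sigma=4\pi\chi$. We assume:

$$\text{every smooth enclosing hypersurface has a component }\Sigma\text{ with }\ \sigma(\Sigma)\le kd(d-1)|N|^{2/d}. \tag{0.4}$$

Some such condition is to be expected, since the Horowitz–Myers soliton [HM] fills in a flat torus with negative mass.

**Theorem A.** *Let $(M,g)$ be asymptotically locally hyperbolic and satisfy (0.4). Suppose $s\ge-n(n-1)$ on $M$ and $H\le0$ on $\partial M$. Let $A$ be the infimum of the areas of enclosing hypersurfaces. Then*

$$m\ \ge\ \frac12\left[\Big(\frac{A}{|N|}\Big)^{\frac{n}{n-1}}+k\Big(\frac{A}{|N|}\Big)^{\frac{n-2}{n-1}}\right]. \tag{0.5}$$

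*Suppose moreover that $\partial M$ is connected and strictly outer-minimizing, and that equality holds. Then $(M,g)$ is the exterior of the horizon in a Kottler metric of mass $m$, over a manifold with the same volume and scalar curvature as $(N,\gamma)$.*

In (0.5) the boundary may be disconnected. If it is outer-minimizing, for instance an outermost minimal hypersurface, then $A$ is its total area.

**Corollary 0.1.** *Suppose $M$ is orientable and the projection of the end onto $N$ extends to a continuous map $M\to N$. Then (0.4) holds, and so Theorem A applies, when $(N,\gamma)$ is*

*(i) a flat or hyperbolic surface, $n=3$;*

*(ii) a flat torus, $3\le n\le7$;*

*(iii) a hyperbolic 3-manifold, $n=4$.*

Case (i) is the Penrose inequality for black holes of positive genus, proposed by Gibbons [Gi] and Chruściel–Simon [CS]. The closest earlier result is that of Lee–Neves [LN]. They proved (0.5) in dimension 3 with $\sup\mu$ in place of $m$, assuming $\sup\mu\le0$. The inequality is also known for graphs over Kottler spaces [GWWX]. For toroidal infinity, positivity of the mass is proved in [CGNP], and a Penrose-type bound with a metric-dependent constant in [AHK]. Neves [Ne] showed that inverse mean curvature flow need not recover the mass at a hyperbolic infinity. That is the source of the restrictions in [LN].

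Our proof replaces the Hawking mass by a new functional. For a domain $E$ whose boundary satisfies $0\le H\le d$, put

$$\mathfrak m(E)=\frac1{2|N|}\inf\left\{\int_{\partial E}\Big[r\Big(1-\frac{H^2}{d^2}\Big)+\frac kr\Big]dA\ :\ r\in C^0(\partial E),\ r>0,\ \int_{\partial E}r^{-d}dA\le|N|\right\}. \tag{0.6}$$

Restricting to constant $r$ gives the Hawking mass. In §2 we define a class $\mathcal C_0$ of domains whose boundaries are outer-minimizing and have $H\le d$ in a variational sense. Write $P(E)$ for the area of $\partial E$.

**Theorem B.** *Under the hypotheses of Theorem A, for every $E\in\mathcal C_0$ and every $a\ge P(E)$ there is $E'\in\mathcal C_0$ with*

$$E'\supset E,\qquad P(E')=a,\qquad \mathfrak m(E')\ge\mathfrak m(E).$$

**Theorem C.** *For every $\varepsilon>0$ there is $a<\infty$ such that $\mathfrak m(E)\le m+\varepsilon$ for all $E\in\mathcal C_0$ with $P(E)\ge a$.*

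Theorem B is a form of Geroch monotonicity valid in dimensions 3 through 7. Theorem C requires no roundness or smoothness of the large hypersurfaces, which is how the obstruction of [Ne] is avoided. The method does not cover spherical infinity, $k=1$, for a reason explained in §1.

Several ingredients come from earlier work. Minimizing hulls are used as in [HI]. Variations by a first eigenfunction, and area bounds for horizons in terms of the Sigma constant, appear in [CG], [GS]. Lemma 2.4 is a spectral form of the inequality underlying [AnII, Prop. 3.1]. As in [AnII], we work with extremizers of a perturbed functional rather than with a flow.

## 1. Remarks on the Choice of the Mass Functional.

Only formulas (1.1)–(1.3) of this section are used later.

Let $\Sigma$ be a hypersurface with unit normal $\nu$, second fundamental form $B$ and trace-free part $B^\circ$. Put $\eta=H/d$. Under a variation with normal speed $\phi$,

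$$\dot H=J\phi,\qquad J=-\Delta-|B|^2-Ric(\nu,\nu). \tag{1.1}$$

Given a positive function $r$ on $\Sigma$, set

$$U=\frac{nd}2(1-\eta^2)+\frac{kd(d-1)}{2r^2}. \tag{1.2}$$

The Gauss equation gives

$$J-U=-\Delta+\frac12\big(s_\Sigma-kd(d-1)r^{-2}\big)-\frac12\big(s+nd+|B^\circ|^2\big). \tag{1.3}$$

On the level sets of the Kottler metric, $J1=U$.

Geroch's argument [Ge] takes $r$ constant and $\phi=1/H$, and applies Gauss–Bonnet. Instead, let $r$ vary from point to point, and transport it so that the measure $r^{-d}dA$ is preserved. If this measure has total mass at most $|N|$, then (0.4) forces the first eigenvalue $\lambda$ of $J-U$ to be non-positive. Moving by the first eigenfunction gives, at every point,

$$\frac{d}{dt}\,\frac12\big[r^{n}(1-\eta^2)+kr^{d-1}\big]=-\frac{\lambda}{d}\,r^n\eta\,\phi\ \ge0.$$

Thus a pointwise Hawking mass is monotone, in any dimension.

The infimum in (0.6) removes the dependence on the history of $r$, and it leaves us free to choose $r$ near infinity. This uses the convexity of the integrand in $r^{-d}$, which holds when $k\le0$ and $\eta\le1$. For $k=1$, large spheres have $\eta>1$ and the convexity is lost.

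For $k=0$ the infimum is explicit:

$$\mathfrak m(E)=\frac12\Big(\frac1{|N|}\int_{\partial E}(1-\eta^2)^{d/n}\Big)^{n/d}.$$

When $n=3$, the same exponent $2/3$ occurs in Roesch's mass for null cones [Ro].

## 2. Brief Background.

We use the theory of sets of finite perimeter as in [Ma]. Attach an open collar $K$ to $\partial M$ and extend $g$ smoothly. Since $H\le0$ on $\partial M$, we may take $K$ so thin that the hypersurfaces parallel to $\partial M$ in $K$ have $H\le d$.

A *region* is a set $E\supset K$ of finite perimeter $P(E)$ such that $E\setminus K$ is bounded. Let $V(E)=vol(E\setminus K)$. For large $T$, let $D_T$ be the region bounded by $\{\rho=T\}$. Recall that

$$P(E\cup F)+P(E\cap F)\le P(E)+P(F). \tag{2.1}$$

For $\delta\in[0,1]$, consider the condition

$$P(E)\le P(F)+d(1+\delta)\,vol(E\setminus F)\quad\text{for all regions }F. \tag{2.2}$$

By (2.1), it suffices to check this for $F\supset E$ and for $F\subset E$. The first case says that $E$ is *outer-minimizing*. It is *strictly* so if $P(F)>P(E)$ for every larger region $F$.

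**Lemma 2.1.** *Suppose $E$ satisfies (2.2). Then $\partial E$ is a compact embedded hypersurface of class $W^{2,p}$ for all $p<\infty$, and $0\le\eta\le1+\delta$ almost everywhere. In balls of a fixed radius centered on $\partial E$, the set $E$ is a subgraph with bounded $C^{1,\alpha}$ norm, the constants depending only on $(M,g)$.*

*Moreover, every component of $M\setminus E$ is unbounded, and the area of $\partial E\cap D_T$ is bounded in terms of $T$.*

*Proof.* Let $F$ be a compact perturbation of $E$ which need not contain $K$. The divergence theorem on $K\setminus F$ gives $P(F\cup K)\le P(F)+d\,vol(K\setminus F)$. So (2.2) holds for such $F$ too, and $E$ is an almost minimizer of perimeter.

Since $n\le7$ and $M$ has bounded geometry, the uniform $C^{1,\alpha}$ estimate is the standard regularity theorem [Ma, Part III]. This is the only place where the dimension is restricted. Outward and inward variations give $0\le H\le d(1+\delta)$ weakly, and elliptic theory gives $W^{2,p}$ regularity.

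The last two statements follow by filling in a bounded component, and by comparison with $E\cup D_{2T}$. ∎

Let $\mathcal C_\delta$ be the class of regions satisfying (2.2), all of whose components meet $K$.

**Lemma 2.2.** *Let $E_j\in\mathcal C_{\delta_j}$, with $\delta_j\to\delta$ and $P(E_j)\le a$. Then the $E_j$ lie in a fixed $D_T$, with $T$ depending only on $a$. A subsequence converges to some $E\in\mathcal C_\delta$, with $\partial E_j\to\partial E$ in $C^1$ and the mean curvatures converging weakly.*

*Proof.* By Lemma 2.1, $\partial E_j$ is covered by $C(a)$ unit balls. Choose $t_1$ so that the cross-sections beyond $t_1$ have area larger than $2a$. Then $\partial E_j$ misses a cross-section $\{t=t_j\}$ with $t_1\le t_j\le t_1+C'(a)$.

If this cross-section lay in $E_j$, every outward $t$-line from it would meet $\partial E_j$, giving $P(E_j)>a$. So it is disjoint from $E_j$. Since all components of $E_j$ meet $K$, it encloses $E_j$.

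The uniform estimates now give convergence. Both conditions defining $\mathcal C_\delta$ pass to the limit. ∎

**Lemma 2.3.** *Let $E$ be a region with $W^{2,p}$ boundary, all of whose components meet $K$. Suppose (2.2) holds for all $F\subset E$. Then there is a largest region $E^*$ minimizing perimeter among regions containing $E$. It belongs to $\mathcal C_\delta$ and is strictly outer-minimizing. Its mean curvature equals that of $\partial E$ almost everywhere on $\partial E^*\cap\partial E$, and vanishes elsewhere.*

*Proof.* The far cross-sections are mean convex, so intersecting with a large $D_T$ decreases perimeter. Hence minimizers exist, and by (2.1) there is a largest one. It is strictly outer-minimizing, and each of its components meets $E$.

For $F\subset E^*$, (2.1) gives

$$P(E^*)\le P(F\cup E)\le P(F)+P(E)-P(F\cap E)\le P(F)+d(1+\delta)\,vol(E\setminus F).$$

So $E^*\in\mathcal C_\delta$. Away from $\partial E$ its boundary is minimal. On the contact set, two $W^{2,p}$ graphs have the same second derivatives almost everywhere. ∎

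On a $W^{2,p}$ hypersurface, $s_\Sigma\in L^{p/2}$ is defined by the Gauss equation, so (1.3) remains valid. The next lemma is the only use of (0.4).

**Lemma 2.4.** *Let $E\in\mathcal C_\delta$. Let $r:\partial E\to(0,\infty]$ be measurable and bounded away from $0$, with $\int_{\partial E}r^{-d}\le|N|$. Then there are a component $\Sigma$ of $\partial E$ and a non-zero $\zeta\in W^{1,2}(\Sigma)$ such that*

$$\int_\Sigma3|\nabla\zeta|^2+\big(s_\Sigma-kd(d-1)r^{-2}\big)\zeta^2\le0. \tag{2.3}$$

*In particular, if $s\ge-nd$, the first eigenvalue of $J-U$ on $\Sigma$ is non-positive.*

*Proof.* Approximate $\partial E$ in $W^{2,p}$ by smooth enclosing hypersurfaces. By (0.4), some component $\Sigma$ has $\sigma(\Sigma)\le\mathcal Y:=kd(d-1)|N|^{2/d}$. If $d=2$, take $\zeta=1$ and use Gauss–Bonnet.

Let $d\ge3$, and suppose (2.3) fails for all $\zeta\ne0$. Then the quadratic form in (2.3) is coercive on $W^{1,2}$. Since $4(d-1)/(d-2)>3$ and $k\le0$, Hölder's inequality gives $c>0$ with

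$$\int_\Sigma\frac{4(d-1)}{d-2}|\nabla\zeta|^2+s_\Sigma\zeta^2\ \ge\ c\|\zeta\|_{W^{1,2}}^2+\mathcal Y\,\|\zeta\|^2_{L^{2d/(d-2)}}.$$

The metrics of the smooth approximations converge uniformly, and their scalar curvatures converge in $L^{p/2}$. So this inequality persists for them, with $c/2$ in place of $c$. Their Yamabe constants then exceed $\mathcal Y$, a contradiction.

The last statement follows from (1.3). ∎

## 3. Basic Properties of the Mass Functional.

We need a perturbation of (0.6). For $E\in\mathcal C_\delta$ put

$$y=1+3\delta-\eta^2\ \ge0,$$

and define $\mathfrak m_\delta(E)$ by (0.6) with $y$ in place of $1-H^2/d^2$. Thus $\mathfrak m_0=\mathfrak m$. If $0<\delta<1$, then $y$ is bounded away from $0$.

For $\tau>0$ let

$$\Gamma_\tau(y)=\inf_{r>0}\big(ry+k/r+\tau r^{-d}\big),\qquad \mathcal F_\tau(E)=\int_{\partial E}\Gamma_\tau(y)\,dA-\tau|N|. \tag{3.1}$$

The function $\Gamma_\tau$ is continuous, concave and increasing on $[0,\infty)$. The infimum is attained at the unique solution $r=r_\tau(y)$ of

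$$d\tau=r^ny-kr^{d-1}. \tag{3.2}$$

The one exception is $k=y=0$, where we put $r_\tau=\infty$. From (3.2),

$$\Gamma_\tau'(y)=r,\qquad d\,\Gamma_\tau(y)=nry+(d-1)k/r. \tag{3.3}$$

Combining this with (1.2), for $r=r_\tau(y)$, gives the identity behind Theorem B:

$$d\,\Gamma_\tau(y)-\frac2d\,rU=3n\delta r\ \ge0. \tag{3.4}$$

**Lemma 3.1.** *(i) $2|N|\,\mathfrak m_\delta(E)=\sup_{\tau>0}\mathcal F_\tau(E)$. Unless $k=0$ and $y\equiv0$, the supremum is attained at a value $\tau$ with $\int_{\partial E}r_\tau^{-d}=|N|$.*

*(ii) If $\eta$ is constant and $P(E)=|N|r^d$, then $\mathfrak m(E)=\frac12\big(r^n(1-\eta^2)+kr^{d-1}\big)$.*

*(iii) Under the convergence of Lemma 2.2, $\limsup\mathfrak m_{\delta_j}(E_j)\le\mathfrak m_\delta(E)$.*

*Proof.* The inequality $\mathcal F_\tau\le2|N|\mathfrak m_\delta$ is immediate from the definitions. If $k=0$ and $y\equiv0$, both sides in (i) vanish.

Otherwise, by (3.2), $\int r_\tau^{-d}$ decreases continuously from $\infty$ to $0$ as $\tau$ increases. Choose $\tau$ for which it equals $|N|$. Then $\mathcal F_\tau=\int(r_\tau y+k/r_\tau)$. Truncating $r_\tau$ and approximating by continuous functions gives the reverse inequality. This proves (i).

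In the situation of (ii), $r_\tau$ is constant, and the formula follows.

For (iii), extend a continuous competitor $r$ from $\partial E$ to a neighborhood. After multiplication by constants tending to $1$, it is a competitor on $\partial E_j$. The integral $\int r\eta^2$ is lower semicontinuous under weak convergence. ∎

**Lemma 3.2.** *Let $E$ be as in Lemma 2.3, with $|\eta|\le1+\delta$. Then*

$$\mathcal F_\tau(E^*)\ \ge\ \mathcal F_\tau(E)-\Gamma_\tau(1+3\delta)\big(P(E)-P(E^*)\big). \tag{3.5}$$

*In particular, $\mathfrak m_\delta(E^*)\ge\mathfrak m_\delta(E)$ for $E\in\mathcal C_\delta$. For such $E$, (3.5) is strict if $\eta>0$ everywhere and $E^*\ne E$.*

*Proof.* The function $\Gamma_\tau(1+3\delta)-\Gamma_\tau(y)$ is non-negative and vanishes exactly where $\eta=0$. By Lemma 2.3, its integral over $\partial E^*$ equals its integral over $\partial E\cap\partial E^*$. This gives (3.5).

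If $E\in\mathcal C_\delta$, then $P(E^*)=P(E)$. If also $E^*\ne E$, then $\partial E\setminus\partial E^*$ has positive area, which gives the strict inequality. ∎

## 4. Deformations and Monotonicity.

The hypersurfaces at hand are not smooth enough to be moved exactly along their normals. The following substitute is proved in Appendix A. Fix $p>n$.

**Lemma 4.1.** *Let $\Sigma$ be a component of $\partial E$, with $E\in\mathcal C_\delta$. Let $\phi\in W^{2,p}(\Sigma)$ be positive, with $J\phi\in L^\infty$. For every $\kappa>0$ there is a $C^1$ curve $\iota_t$, $0\le t\le t_\kappa$, of $W^{2,p}$ embeddings of $\Sigma$, starting at the inclusion, such that*

$$\|\partial_t\iota_t-\phi\nu\|_{W^{1,p}\cap C^0}\le\kappa,\qquad\|H_t-H-tJ\phi\|_{L^\infty}\le\kappa t. \tag{4.1}$$

**Proposition 4.2.** *Let $E\in\mathcal C_\delta$ be strictly outer-minimizing, let $\tau>0$, and define $U$ using $r=r_\tau(y)$. Let $\Sigma$ and $\phi$ be as in Lemma 4.1, and write $J\phi=(U+\xi)\phi$. Suppose that for some $c>0$,*

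$$U+\xi\le-c\quad\text{a.e. on }\ \Sigma\cap\{\eta\ge1+\delta-c\}. \tag{4.2}$$

*Then for every $\varepsilon>0$ there are $E_t\in\mathcal C_\delta$, containing $E$ and converging to $E$ as $t\to0$, such that for small $t>0$,*

$$V(E_t)\ge V(E)+\frac t2\int_\Sigma\phi,\qquad \mathcal F_\tau(E_t)\ge\mathcal F_\tau(E)-t\Big(\frac2d\int_\Sigma r\eta\,\xi\,\phi+\varepsilon\Big). \tag{4.3}$$

*If $k=\delta=0$, then $r$ in (4.3) is to be replaced by $\min(r,r_1)$, for any sufficiently large constant $r_1$.*

*Proof.* Take $\kappa$ small. Let $F_t$ be the region obtained from $E$ by moving $\Sigma$ to $\iota_t(\Sigma)$. Constants $C$ below are independent of $\kappa$ and $t$.

**Step 1. The deformed regions.** By (4.1) and (4.2), $|\eta_t|\le1+\delta$ for small $t$. The hypersurfaces $\iota_u(\Sigma)$, $0\le u\le t$, foliate $F_t\setminus E$. Their unit normal field is continuous and of class $W^{1,p}$, and its divergence is $H_u\le d(1+\delta)$.

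By the divergence theorem, $F_t$ satisfies (2.2) against all regions between $E$ and $F_t$. For an arbitrary region $F\subset F_t$, (2.1) gives

$$P(F\cup E)\le P(F)+d(1+\delta)\,vol(E\setminus F).$$

So $F_t$ satisfies (2.2) against $F$ as well. Define $E_t=F_t^*\in\mathcal C_\delta$. The volume estimate in (4.3) is clear.

Any limit of the $E_t$ as $t\to0$ contains $E$ and has perimeter at most $P(E)$. Since $E$ is strictly outer-minimizing, $E_t\to E$. By Lemma 2.2 the convergence is in $C^1$.

**Step 2. Taking the hull loses little area.** Choose a smooth vector field $X$, supported near $\Sigma$, with $\phi-3\kappa<\langle X,\nu\rangle<\phi-2\kappa$ on $\Sigma$. Its flow satisfies $\Phi_t(E)\subset F_t\subset E_t$ for small $t$. Hence

$$P(E)\le P(\Phi_{-t}E_t)=P(E_t)-t\int_{\partial E_t}div_{\partial E_t}X+O(t^2).$$

The last integral converges to $\int_\Sigma H\langle X,\nu\rangle$. On the other hand, (4.1) gives $P(F_t)\le P(E)+t\int_\Sigma H\phi+C\kappa t$. Therefore $0\le P(F_t)-P(E_t)\le C\kappa t$ for small $t$. By (3.5),

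$$\mathcal F_\tau(E_t)\ge\mathcal F_\tau(F_t)-C\kappa t.$$

**Step 3. The first variation.** Suppose first that $\delta>0$ or $k=-1$, with $y>0$ if $k=0$. Then $\Gamma_\tau$ is $C^1$ on the relevant range. By (4.1), (3.3) and (3.4), for small $t$,

$$\frac{\mathcal F_\tau(F_t)-\mathcal F_\tau(E)}t\ \ge\ \int_\Sigma\Big(d\,\Gamma_\tau-\frac2dr(U+\xi)\Big)\eta\,\phi-C\kappa\ \ge\ -\frac2d\int_\Sigma r\eta\,\xi\,\phi-C\kappa.$$

If $k=0$, then $\Gamma_\tau'=r$ is unbounded near $y=0$. By (4.2), however, $y$ increases under the deformation wherever it is small. So the first inequality holds with $\min(r,r_1)$ in place of $r$, for large $r_1$. When $\delta=0$ we have $U\ge0$, so (3.4) also remains true as an inequality after this replacement.

Choosing $\kappa$ small completes the proof. (We use the proposition only for $0\le\delta<1$, where these cases are exhaustive.) ∎

**Proof of Theorem B.** Fix $0<\delta<1$, and maximize

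$$\mathfrak m_\delta(F)+\delta V(F)\quad\text{over}\quad\{F\in\mathcal C_\delta:\ F\supset E,\ P(F)\le a\}.$$

A maximizer $F_\delta$ exists by Lemma 2.2 and Lemma 3.1(iii). By Lemma 3.2 and the volume term, $F_\delta^*=F_\delta$. So $F_\delta$ is strictly outer-minimizing.

We claim that $P(F_\delta)=a$. Suppose not. Choose $\tau$ as in Lemma 3.1(i), so that $\int r_\tau^{-d}=|N|$. By Lemma 2.4, on some component $\Sigma$ the operator $J-U$ has first eigenvalue $\lambda\le0$. Its potential lies in every $L^p$, so the first eigenfunction $\phi$ is positive and belongs to $W^{2,p}$.

Where $\eta\ge1+\delta/2$ we have $U\le-nd\delta/2$. So (4.2) holds with $\xi=\lambda$. For small $\varepsilon$ and $t$, Proposition 4.2 then gives an admissible region with a larger value of $\mathfrak m_\delta+\delta V$. This proves the claim.

By Lemma 2.2, $V(F_\delta)\le C(a)$. Hence

$$\mathfrak m_\delta(F_\delta)\ge\mathfrak m_\delta(E)-\delta C(a)\ge\mathfrak m(E)-\delta C(a).$$

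Let $\delta\to0$, and apply Lemma 2.2 and Lemma 3.1(iii). ∎

## 5. Results on the Asymptotics.

In this section $E\in\mathcal C_0$ and $\Sigma=\partial E$. All constants are independent of $E$ and of $\tau$. On the end, put

$$\cos\theta=\langle\nu,\partial_t\rangle,\qquad h=\rho'/\rho=(1+k\rho^{-2})^{1/2}.$$

Primes denote $t$-derivatives. Note that $h'\ge0$.

A hypersurface of large area could have thin fingers reaching back to the compact part of $M$. The first lemma shows that such a finger forces a definite amount of tilt.

**Lemma 5.1.** *There is $c>0$ such that, for all large $T$, if $\Sigma$ meets $D_T$ and $E\not\subset D_{4T}$, then*

$$\Theta:=\int_{\Sigma\cap\{T\le\rho\le4T\}}(1-\cos\theta)\ \ge\ c\,T^{-1/(2n)}.$$

*Proof.* Let $I=\{2T\le\rho\le3T\}$. If $\cos\theta\le1/2$ at some point of $\Sigma\cap I$, then $\Theta\ge c$ by the uniform $C^{1,\alpha}$ estimate.

Otherwise, every $t$-line which meets $\Sigma$ in $I$ leaves $E$ there. So it meets $\Sigma\cap I$ at most once. Let $u(x)$ be the length of the part of the $t$-line over $x\in N$ which lies in $E\cap I$. This function is Lipschitz, and

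$$|\nabla u|_\gamma\le CT,\qquad\int_N|\nabla u|_\gamma^2\le CT^{2-d}\,\Theta.$$

Since all components of $E$ meet $K$, the set $E$ meets $\{\rho=3T\}$. Over such a point, $u$ equals the full length of the segment. Since all components of $M\setminus E$ are unbounded, $M\setminus E$ meets $\{\rho=2T\}$. Over such a point, $u=0$. Hence $osc\,u\ge c$.

Morrey's inequality on $N$, with exponent $b=d+\frac1{2n}$, now gives

$$c\le\int_N|\nabla u|^b\le CT^{b-d}\,\Theta.\qquad∎$$

Fix $\varepsilon>0$. Given $\tau>0$, we test (3.1) with the radius

$$R=\max\{\rho,\ (\tau\rho)^{1/n}\},\qquad\beta=R/\rho\ge1. \tag{5.1}$$

Define on the end

$$\Psi=\tau\beta^{-d}-k\rho^{d-1}(\beta-\beta^{-1})+2\beta(\mu+\varepsilon). \tag{5.2}$$

Where $\rho^d\ge\tau$ we have $\Psi=\tau+2\mu+2\varepsilon$. Where $\rho^d\le\tau$ we have $\beta=(\tau\rho^{-d})^{1/n}$ and $\tau\beta^{-d}=\beta\rho^d$, so that

$$\rho\,\partial_\rho\Psi=\frac{d^2}n\beta\rho^d+O(\beta\rho^{d-1}).$$

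Thus for $\rho$ large, independently of $\tau$,

$$\partial_t\Psi\ge0,\qquad|\Psi|\le C\beta\rho^d. \tag{5.3}$$

Let $W=j^{-1}\partial_t$, where $j=\rho^d(1+O(\rho^{-n}))$ is the volume density of the cross-sections relative to $\gamma$. This vector field is divergence free.

For a Lipschitz vector field $X$, write $\mathcal D(X)=div_\Sigma X-H\langle X,\nu\rangle$. The integral of $\mathcal D(X)$ over $\Sigma$ vanishes.

**Lemma 5.2.** *Let $X=f\partial_t$ with $f=\frac2dRh$. There is $S=S(\varepsilon)$ such that, almost everywhere on $\Sigma\cap\{\rho\ge S\}$,*

$$\Gamma_\tau(1-\eta^2)\ \le\ \mathcal D(X)+\Psi\langle W,\nu\rangle-\frac1{4n}R(1-\cos\theta). \tag{5.4}$$

*Proof.* Using $r=R$ in (3.1), and $1=h^2-k\rho^{-2}$, we get

$$\Gamma_\tau(1-\eta^2)\le R(h^2-\eta^2)+\rho^{-d}\big(\Psi-2\beta(\mu+\varepsilon)\big). \tag{5.5}$$

There is the algebraic identity

$$R(h^2-\eta^2)=f(dh-H\cos\theta)-R\big[(\eta-h\cos\theta)^2+h^2\sin^2\theta\big]. \tag{5.6}$$

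By (0.2), the cross-sections have second fundamental form $hg-\frac n2\rho^{2-n}q+o(\rho^{-n})$. Their mean curvature is therefore $d(h-\mu\rho^{-n})+o(\rho^{-n})$. It follows that

$$\mathcal D(X)=f(dh-H\cos\theta)+(f'-fh)\sin^2\theta-f\rho^{-n}\big(d\mu+o(1)+O(\sin^2\theta)\big). \tag{5.7}$$

Since $R'\ge Rh/n$, $h'\ge0$ and $d\ge2$, we have $f'-fh\ge(\frac1n-1)Rh^2$. Since $\eta\ge0$, we also have

$$(\eta-h\cos\theta)^2+\frac1nh^2\sin^2\theta\ \ge\ \frac{h^2}{2n}(1-\cos\theta).$$

For $\cos\theta\ge0$ this follows from the second term alone. For $\cos\theta<0$ the left side is at least $h^2/n$.

Now $df\rho^{-n}=2h\beta\rho^{-d}$. So for large $\rho$, (5.6) and (5.7) give

$$R(h^2-\eta^2)\le\mathcal D(X)+\beta\rho^{-d}(2\mu+\varepsilon)-\frac1{3n}R(1-\cos\theta). \tag{5.8}$$

Finally, $\rho^{-d}=\langle W,\nu\rangle+\rho^{-d}(1-\cos\theta)+O(\rho^{-d-n})$. By (5.3),

$$\rho^{-d}\Psi\le\Psi\langle W,\nu\rangle+C\rho^{-1}R(1-\cos\theta)+C\beta\rho^{-n}. \tag{5.9}$$

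Combine (5.5), (5.8) and (5.9). For large $\rho$ the two error terms in (5.9) are absorbed, and (5.4) follows. ∎

**Proof of Theorem C.** Take $S$ so large that (5.3) and (5.4) hold for $\rho\ge S$. Let $\chi(\rho)$ be a cutoff, equal to $0$ for $\rho\le S$ and to $1$ for $\rho\ge2S$. Let $R_*$ be the value of $R$ at $\rho=2S$.

Since $R_*^n\ge\tau$, we have $\Gamma_\tau(1-\eta^2)\le2R_*$. On $\Sigma\cap D_{2S}$, the quantities $\mathcal D(\chi X)$ and $\chi\Psi\langle W,\nu\rangle$ are bounded by $C(S)R_*$. The area of $\Sigma\cap D_{2S}$ is at most $C(S)$.

The divergence theorem gives

$$\int_\Sigma\chi\Psi\langle W,\nu\rangle=\int_N(\tau+2\mu+2\varepsilon)\,dV_\gamma-\int_{M\setminus E}\partial_t(\chi\Psi)\,dt\,dV_\gamma.$$

By (5.3), the last integrand is non-negative outside $D_{2S}$. Inside $D_{2S}$ it is at least $-C(S)R_*$.

Suppose $\Sigma$ misses $D_{2S}$. Then $D_{2S}\subset E$, and integrating (5.4) gives

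$$\mathcal F_\tau(E)\le2(m+\varepsilon)|N|. \tag{5.10}$$

Suppose instead that $\Sigma$ meets $D_{2S}$. The same integration gives

$$\mathcal F_\tau(E)\le2(m+\varepsilon)|N|+C(S)R_*-\frac1{4n}\int_{\Sigma\cap\{\rho\ge2S\}}R(1-\cos\theta).$$

For $\rho\ge T\ge2S$, (5.1) gives $R\ge R_*(T/2S)^{1/n}$. If $E\not\subset D_{4T}$, Lemma 5.1 shows that the last integral is at least $c(S)R_*T^{1/(2n)}$. For $T$ large, depending only on $S$, we again obtain (5.10).

Since $E$ is outer-minimizing, $P(E)>P(D_{4T})$ implies $E\not\subset D_{4T}$. For such $E$, (5.10) holds for every $\tau$. Lemma 3.1(i) completes the proof. ∎

## 6. The Penrose Inequality and its Rigidity.

**§6.1. Proof of (0.5).** Theorems B and C together give

$$\mathfrak m(E)\le m\quad\text{for all }E\in\mathcal C_0. \tag{6.1}$$

Apply Lemma 2.3 to the region $K$. Its hull $K^*$ belongs to $\mathcal C_0$ and has perimeter $A$. The mean curvature of $\partial K^*$ is non-negative by Lemma 2.1. It is non-positive by Lemma 2.3 and the hypothesis on $\partial M$. So it vanishes.

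By Lemma 3.1(ii), $\mathfrak m(K^*)$ is the right side of (0.5). ∎

**Proof of Corollary 0.1.** An enclosing hypersurface is homologous to a far cross-section. So one of its components $\Sigma$ maps to $N$ with non-zero degree.

In case (i), Kneser's theorem gives $4\pi\chi(\Sigma)\le4\pi\chi(N)=2k|N|$.

In case (ii), $\Sigma$ has no metric of positive scalar curvature [SY]. So $\sigma(\Sigma)\le0$.

In case (iii), the simplicial volumes satisfy $\|\Sigma\|\ge\|N\|>0$. The simplicial volume of a closed orientable 3-manifold is a universal multiple of the total volume $v$ of its hyperbolic pieces [So]. When $v>0$, Perelman's work gives $\sigma=-6v^{2/3}$, cf. [An], [KL, §93]. Hence $\sigma(\Sigma)\le-6|N|^{2/3}$. ∎

**§6.2. The case of equality.** Suppose that $\partial M$ is connected, that $K$ is strictly outer-minimizing, and that equality holds in (0.5). Write $A=|N|r_o^d$.

The boundary is a stable minimal hypersurface, so the first eigenvalue of $J$ on it is non-negative. Lemma 2.4 with $r\equiv r_o$ then gives $U\ge0$ on $\partial M$. This says $nr_o^2+k(d-1)\ge0$. It follows that, for $r>r_o$,

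$$\tfrac12(r^n+kr^{d-1})>m,\qquad nm-kr^{d-1}>0. \tag{6.2}$$

Let $\mathcal Z$ be the set of strictly outer-minimizing $E\in\mathcal C_0$ with connected boundary and $\mathfrak m(E)=m$. It contains $K$.

Let $E\in\mathcal Z$ and $a>P(E)$. Take the hull of the region given by Theorem B. By Lemma 3.2 and (6.1), this is a strictly outer-minimizing region $E_a\supset E$ with $P(E_a)=a$ and $\mathfrak m(E_a)=m$. As $a\downarrow P(E)$, strictness and Lemma 2.2 give $E_a\to E$ in $C^1$. Hence

$$E_a\in\mathcal Z\quad\text{for all }a\text{ slightly larger than }P(E). \tag{6.3}$$

**Lemma 6.1.** *Let $E\in\mathcal Z$, with $P(E)=|N|r^d$ and $r>r_o$. Then $\Sigma=\partial E$ is smooth and umbilic, and*

$$\eta^2=1+kr^{-2}-2mr^{-n},\qquad s_\Sigma=kd(d-1)r^{-2},\qquad J1=U>0.$$

*Proof.* By (6.2) and Lemma 3.1(ii), $\eta\not\equiv0$. If $k=0$ then $m>0$, so $y\not\equiv0$. Choose $\tau$ as in Lemma 3.1(i). By (6.1) and Proposition 4.2,

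$$\int_\Sigma r_\tau\eta\,\xi\,\phi\ge0 \tag{6.4}$$

whenever $\phi$ and $\xi$ satisfy the hypotheses of that proposition. Here $r_\tau$ is truncated if $k=0$. Note that $U\le ndc$ on $\{\eta\ge1-c\}$.

If the first eigenvalue $\lambda$ of $J-U$ were negative, then $\xi=\lambda$ would satisfy (4.2) and contradict (6.4). So $\lambda=0$.

Insert the function $\zeta$ of Lemma 2.4 into the quadratic form of (1.3). The coefficient $3$ in (2.3) exceeds the coefficient $2$ arising from (1.3). Hence $\zeta$ is constant, $B^\circ=0$, and $s=-nd$ along $\Sigma$. Moreover $\zeta$ is a first eigenfunction, so $(J-U)1=0$ and $s_\Sigma=kd(d-1)r_\tau^{-2}$.

Suppose $\eta$ is not constant. Choose $c_1<1$ such that the sets $\Sigma_-=\{\eta\le c_1\}$ and $\Sigma_+=\{\eta>c_1\}$ both have positive area. Let $\xi_o=1/|\Sigma_-|$ on $\Sigma_-$ and $\xi_o=-1/|\Sigma_+|$ on $\Sigma_+$. This function has mean zero, so we can solve $(J-U)\psi=\xi_o$.

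For small $\varepsilon>0$, the function $\phi=1+\varepsilon\psi$ is positive, and $\xi=\varepsilon\xi_o/\phi$ satisfies (4.2). Since $r_\tau\eta$ is a strictly increasing function of $\eta$, this contradicts (6.4).

So $\eta$ is constant, $\Sigma$ is smooth, and $r_\tau=r$. The formula for $\eta$ follows from Lemma 3.1(ii). Finally, $U=d\,r^{-n}(nm-kr^{d-1})$, which is positive by (6.2). ∎

Let $E\in\mathcal Z$ with $P(E)>A$. By Lemma 6.1, $J$ is positive on $\partial E$. So the nearby hypersurfaces of constant mean curvature form a smooth foliation, parametrized by $H$, with normal speed $J^{-1}1$.

The boundaries of the $E_a$ in (6.3) converge smoothly to $\partial E$. Their mean curvature is a continuous, strictly increasing function of $a$. They are therefore exactly the leaves on the outer side of $\partial E$, near $\partial E$.

On each of these leaves the speed $J^{-1}1=1/U$ is constant, so the leaves are parallel. They are also umbilic. Thus the metric there is

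$$dt^2+r(t)^2\gamma',\qquad(r')^2=r^2+k-2mr^{1-d}, \tag{6.5}$$

where $\gamma'$ has volume $|N|$ and scalar curvature $kd(d-1)$.

A limit of such leaves with bounded area bounds a region in $\mathcal C_0$. This region has connected boundary, constant $\eta>0$, and $\mathfrak m=m$. By Lemma 3.2 and (6.1) it is strictly outer-minimizing, so it belongs to $\mathcal Z$. The foliation therefore continues for all time, and (6.5) describes all of $M\setminus E$.

Apply this to the regions $E_a\to K$ of (6.3), and let $a\downarrow A$. We find that $M$ is the warped product (6.5) starting at $r=r_o$. This is the Kottler exterior, and the proof of Theorem A is complete. ∎

## Appendix A.

We prove Lemma 4.1. Parametrize $\Sigma$ as a graph over a nearby smooth hypersurface. Then $\nu\in W^{1,b}$ for every $b<\infty$.

Let $Z$ be a unit vector field along $\Sigma$, of class $W^{2,p}$ and transverse to $\Sigma$. Let $H(w)$ be the mean curvature of the embedding $\exp(wZ)$. Mean curvature is quasilinear of second order and $p>n$. So $w\mapsto H(w)$ is a smooth map from a neighborhood of $0$ in $W^{2,p}$ to $L^p$.

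The variation of $H$ along an arbitrary vector field $X$ is

$$-\langle\Delta X,\nu\rangle-2B^{ij}\langle\nabla_iX,e_j\rangle-Ric(X,\nu).$$

This is classical for smooth hypersurfaces, and it extends by continuity. So the derivative of $H(w)$ at $w=0$ is

$$J_Z\psi=-\langle Z,\nu\rangle\Delta\psi-2\langle\nabla_{\nabla\psi}Z,\nu\rangle-2B(\nabla\psi,Z^T)-\big(\langle\Delta Z,\nu\rangle+2B^{ij}\langle\nabla_iZ,e_j\rangle+Ric(Z,\nu)\big)\psi.$$

Now obtain $Z$ by mollifying $\nu$ at scale $\varepsilon$ and normalizing. For every $b<\infty$, as $\varepsilon\to0$,

$$Z\to\nu\ \text{ in }W^{1,b},\qquad\|Z-\nu\|_{L^b}=O(\varepsilon),\qquad\|Z\|_{W^{2,b}}=o(1/\varepsilon).$$

Since $|Z|=1$, it follows that

$$\langle\Delta Z,\nu\rangle=-|\nabla Z|^2+\langle\Delta Z,\nu-Z\rangle\ \longrightarrow\ -|B|^2\quad\text{in }L^p.$$

The other coefficients converge directly. Hence $J_Z\to J$ in the operator norm from $W^{2,p}$ to $L^p$.

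Put $Q=J\phi/\phi\in L^\infty$. Since $\phi>0$, it is the first eigenfunction of the self-adjoint operator $J-Q$, and it spans the kernel. Therefore

$$(\psi,c)\mapsto\Big((J-Q)\psi-c,\ \int_\Sigma\psi\Big)$$

is an isomorphism $W^{2,p}\times\mathbb R\to L^p\times\mathbb R$. For small $\varepsilon$, the same is true with $J_Z$ in place of $J$.

The implicit function theorem now gives a smooth curve $(w_t,c_t)$ through $(0,0)$ solving

$$H(w_t)=H+Qw_t+c_t,\qquad\int_\Sigma w_t=t\int_\Sigma\phi.$$

As $\varepsilon\to0$, its derivative at $t=0$ tends to $(\phi,0)$ in $W^{2,p}\times\mathbb R$. Since $Q$ is bounded and $W^{2,p}\subset C^1$, the embeddings $\iota_t=\exp(w_tZ)$ satisfy (4.1) once $\varepsilon$, and then $t$, are small. ∎
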